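# The undamped Landau–Lifshitz equation with moving Bloch points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Landau–Lifshitz equation without Gilbert damping from $\mathbb T^3$ to $S^2$, for a class of large data with finitely many point singularities. This class is dense in the energy space. We prove local existence and uniqueness of a solution whose singular points move along $C^{1,1}$ curves, and we find their law of motion. For data without singularities, we also remove the damping from the local theory for the general Oseen–Frank energy.

## 1. Introduction

For an energy $\int W(n,\nabla n)$ with molecular field $h=-\delta W/\delta n$, the Landau–Lifshitz equation for a unit vector field $n$ is
$$\partial_tn=-\alpha\, n\times(n\times h)+\beta\, n\times h,\qquad \alpha\ge0,\quad\alpha^2+\beta^2=1.\tag{1.1}$$
We work on the flat torus $\mathbb T^3$. Up to a null Lagrangian, the Oseen–Frank density is
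$$W=k_1(\operatorname{div}n)^2+k_2(n\cdot\operatorname{curl}n)^2+k_3|n\times\operatorname{curl}n|^2,\qquad k_1,k_2,k_3>0.\tag{1.2}$$
For $k_1=k_2=k_3=\frac12$ and $(\alpha,\beta)=(0,1)$ we obtain the Schrödinger map equation
$$\partial_tn=n\times\Delta n.\tag{1.3}$$

When $\alpha>0$, singular solutions can be studied by parabolic methods. For equal constants, partially regular global solutions were constructed by Guo–Hong [11] in two dimensions and by Melcher [21] in three. For the energy (1.2) in two dimensions, see Hong–Xin [14] and Pu–Wang–Wang [22]. The latter paper also constructs local strong solutions in three dimensions, using the damping to absorb errors.

Equation (1.3) has global weak solutions and local smooth solutions [23, 8, 20], and it is globally well posed for small critical data on $\mathbb R^d$ [2]. The three-dimensional theory of strong solutions excludes point singularities of nonzero degree, such as $x/|x|$. These *Bloch points* have finite energy, and because of them smooth maps are not dense in $H^1(\mathbb T^3;S^2)$ [4]. They also mediate changes of topology in ferromagnets. The effective field is unbounded at a moving Bloch point, and the resulting difficulties have led to atomistic or regularized models of the core [1, 18]. Linear waves around a Bloch point at rest were studied in [9]. We know of no existence and uniqueness theorem for (1.3) with such singularities.

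We show that (1.3) itself determines their motion. Write $y=r\omega$ with $|\omega|=1$, and let $\mathcal H^k_\gamma$ be the space with norm
$$\|f\|_{k,\gamma}=\sup_{\rho>0}\sum_{j\le k}\rho^{\,j-\gamma-3/2}\|\nabla^jf\|_{L^2(\rho<r<2\rho)}.$$
A map $n:\mathbb T^3\to S^2$ *has Bloch points* $a_1,\dots,a_N$, with orientations $R_i\in O(3)$, if it is $H^3_{\rm loc}$ away from these points and
$$n(a_i+y)-R_i\omega\in\mathcal H^3_1\quad\text{near }y=0.$$
Among homogeneous harmonic maps of degree $\pm1$, the maps $R\omega$ are exactly those that exert no force on the singular point [5].

A *regular solution* on $[0,T]$ has Bloch points on disjoint curves $a_i\in W^{2,\infty}(0,T)$, with $R_i\in H^2(0,T)$. It solves (1.3) off the curves and has the following two properties.

1. Near $y=0$, the function $n(a_i(t)+y,t)-R_i(t)\omega$ and its time derivative are bounded in $\mathcal H^3_1$, and $\partial_t^2[n(a_i(t)+y,t)]$ is bounded in $H^1$.
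2. Locally away from the curves, $n\in L^\infty_tH^4$, $\partial_tn\in L^\infty_tH^3$ and $\partial_t^2n\in L^\infty_tH^1$.

The curves are unknowns. As in other free boundary problems, this regularity imposes compatibility conditions on the data. They are stated in (2.7), and we call the data *admissible* when they hold.

**Theorem 1.1.** *Let $n_0$ be an admissible map with finitely many Bloch points. Then (1.3) has a regular solution with $n(0)=n_0$ on some interval $[0,T]$, $T>0$. Two regular solutions with the same initial value agree wherever both are defined. The solution satisfies (1.3) in distributions on all of $\mathbb T^3$ and conserves energy. Its Bloch points move by the law*
$$\dot a_i(t)=-3R_i(t)^{T}\lim_{r\to0}\frac1{4\pi r^2}\int_{\partial B_r(a_i(t))}n\times\partial_rn.\tag{1.4}$$

**Proposition 1.2.** *A map that equals $R_i\omega$ near each $a_i$ and is smooth elsewhere is admissible. Such maps are dense in $H^1(\mathbb T^3;S^2)$. Each of them can be changed in arbitrarily small balls around the $a_i$ to give admissible data with any prescribed initial velocities $\dot a_i(0)$.*

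Without Bloch points, the method applies to all elastic constants.

**Theorem 1.3.** *Let $k_1,k_2,k_3>0$ and $n_0\in H^5(\mathbb T^3;S^2)$. There is $T>0$, independent of $(\alpha,\beta)$, such that (1.1) has a unique solution with initial value $n_0$ and*
$$n\in L^\infty(0,T;H^5),\qquad\partial_tn\in L^\infty(0,T;H^3).$$
*This includes $\alpha=0$. The solution is a Lipschitz function of $(\alpha,\beta)$ with values in $L^\infty(0,T;H^1)$.*

**Remark 1.4.** We estimate time derivatives by energy methods and recover space derivatives from an elliptic equation, as in [7, 6]. For smooth maps, the Hamiltonian structure prevents a loss of derivatives; compare [3, 10] with the nontrapping theory of [16].

With moving Bloch points that structure fails, because the natural two-form is no longer closed (Lemma 2.3). This resembles the failure of the Jacobi identity near a magnetic monopole [15]. It leaves the term $\int\det(\dot a_i,\ddot a_i,\dddot a_i)\,dt$ in the highest energy estimate, while the energy controls only $\ddot a_i$. The main step is to show that spherical averages solve a Schrödinger equation on a half-line, for which this term is a boundary flux. We bound the flux by a Rellich multiplier, a device familiar from control theory [19].

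Our results are local in time, and we do not claim uniqueness among all weak solutions. We treat Bloch points only for equal elastic constants, since the averaging identity (2.13) is special to that case.

Section 2 constructs the solution and proves Proposition 1.2. Section 3 proves uniqueness. Theorem 1.3 is proved in the Appendix.

## 2. Existence of solutions with Bloch points

### 2.1. The moving frame

Let $n_0$ have Bloch points $\Sigma=\{a_i^0\}$ and orientations $R_i^0$, and put $\sigma_i=\det R_i^0$. From now on $r=\operatorname{dist}(\cdot,\Sigma)$, and near a point of $\Sigma$ the coordinate $y=r\omega$ is centered there. Set $Y=\mathcal H^1_{-1}$. Hardy's inequality and the Sobolev inequalities on dyadic annuli give
$$\mathcal H^1_0\subset H^1\subset Y\subset L^2,\qquad Y\cdot H^1\subset L^2,\qquad \mathcal H^l_\gamma\cdot\mathcal H^k_{\gamma'}\subset\mathcal H^k_{\gamma+\gamma'}\quad(l\ge\max\{k,2\}).\tag{2.1}$$
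Functions in $\mathcal H^2_\gamma$ are $O(r^\gamma)$, and the embedding $\mathcal H^3_1\subset\mathcal H^2_0$ is compact.

Choose cutoffs $\chi_i$ with small disjoint supports, equal to $1$ near $a_i^0$. For $a=(a_i)$ near $a^0$, let $\Phi_a$ be the time-one map of the vector field
$$\tfrac12\sum_i\operatorname{curl}\big(\chi_i\,(a_i-a_i^0)\times y\big).$$
It preserves volume, and near $a_i^0$ it is the translation taking $a_i^0$ to $a_i$.

Fix a unit field $m$ that is smooth off $\Sigma$, equals $R_i^0\omega$ on $\operatorname{supp}\chi_i$, and satisfies $m\cdot n_0>\frac12$. We describe a map $n$ by coordinates $q=(a,\xi)$, where
$$v:=n\circ\Phi_a=\pi(\xi):=\frac{m+\xi}{|m+\xi|},\qquad\xi\perp m.$$
Let $P$ be the orthogonal projection onto $v^\perp$. We call fields orthogonal to $v$ *tangent*.

Variations $\phi=(\phi_a,\phi_\xi)$, with $\phi_a=(\phi_1,\dots,\phi_N)$ and $\phi_\xi\perp m$, are measured in spaces $V$ and $\mathcal B\subset V$ with norms
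$$\|\phi\|_V^2=|\phi_a|^2+\|\phi_\xi\|_{H^1}^2,\qquad\|\phi\|_{\mathcal B}=|\phi_a|+\|\phi_\xi\|_\infty+\|r\nabla\phi_\xi\|_\infty.$$
Primes denote derivatives in the linear coordinates $(a,\xi)$.

The maps with Bloch points near $n_0$ form a Banach manifold $\mathcal M$, parametrized by $(a,R,\zeta)$ through
$$\xi=\sum_i\chi_i\,\pi^{-1}(R_i\omega)+\zeta,\qquad\zeta\in\mathcal H^3_1.$$
Let $q_0\in\mathcal M$ represent $n_0$. A tangent vector $w\in T_q\mathcal M\subset\mathcal B$ has the norm $\|w\|_X=|\dot a|+|\dot R|+\|\dot\zeta\|_{3,1}$.

The variation of $n$ in the direction $\phi$, composed with $\Phi_a$, is
$$I(q)\phi=\pi'(\xi)\phi_\xi-\mathcal X(a,\phi_a)\cdot\nabla v.$$
Here $\mathcal X$ is a smooth vector field, linear in $\phi_a$ and equal to $\phi_i$ near $a_i^0$. For $q\in\mathcal M$, the operator $I$ is bounded from $V$ to $Y$ and compact from $V$ to $L^2$. It is injective, because $b\cdot\nabla\omega\notin H^1_{\rm loc}$ for $b\neq0$. Every tangent field in $H^1$ equals $I\phi$ for some $\phi$ with $\phi_a=0$ and comparable norm.

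Define
$$E(q)=\frac12\int|\nabla n|^2,\qquad\Omega(z,\phi)=-\int v\cdot(Iz\times I\phi),\qquad g(z,\phi)=\int Iz\cdot I\phi.$$
The integrand of $E$ is quadratic in $(\nabla m,\nabla\xi)$, and that of $\Omega$ is quadratic in $(\nabla m,\nabla\xi,z_\xi,\phi_\xi)$. The coefficients are smooth in the undifferentiated variables. Since $1/r\in L^2$, Hardy's inequality and $H^1\subset L^4$ give
$$\begin{aligned}|E^{(k+2)}[\mathbf w](z,\phi)|+\|I^{(k+1)}[\mathbf w,z]\phi\|_2&\le C\|z\|_V\|\phi\|_V,\\ |\Omega^{(k+1)}[\mathbf w,\psi](z,\phi)|&\le C\|\psi\|_V\|z\|_V\|\phi\|_V.\end{aligned}\tag{2.2}$$
These hold for $q$ near $q_0$ in $\mathcal B$ and any list $\mathbf w$ of $k\ge0$ unit vectors of $\mathcal B$.

Put $\tau(q)=(\Delta n+|\nabla n|^2n)\circ\Phi_a$. Since $R\omega$ is harmonic, $\tau:\mathcal M\to Y$ is smooth. Let $\mathcal Lw=-P\tau'[w]$.

**Lemma 2.1 (The first variation).** *For $q\in\mathcal M$, $w\in T_q\mathcal M$ and $\phi\in V$,*
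$$E'\phi=-\int\tau\cdot I\phi,\tag{2.3}$$
$$\int\mathcal Lw\cdot I\phi=\mathcal Q(w,\phi):=E''(w,\phi)+\int\tau\cdot I'[w]\phi.\tag{2.4}$$
*The form $\mathcal Q-E''$ is compact on $V\times V$.*

*Proof.* If $\phi_a=0$, then (2.3) follows from the density in $H^1$ of fields that vanish near $\Sigma$. If $\phi_\xi=0$, integrate by parts outside balls of radius $\rho$. Up to sign, the boundary terms are
$$\int_{r=\rho}\Big(\tfrac12|\nabla v|^2\,\omega\cdot\phi_i-v_r\cdot(\phi_i\cdot\nabla v)\Big)=\int_{S^2}\omega\cdot\phi_i+O(\rho)=O(\rho).$$
Differentiating (2.3) along $\mathcal M$ gives (2.4). Each term of $\mathcal Q-E''$ either has finite rank or is bounded on $L^4\times L^4$. ∎

**Lemma 2.2 (The elliptic estimates).**

(a) *For each compact bilinear form $K$ on $V$ there are $\lambda,c>0$ and a smooth cutoff $0\le\eta\le1$, vanishing near $\Sigma$, such that at $q_0$*
$$E''(z,z)+K(z,z)+\lambda\|\eta Iz\|_2^2\ge c\|z\|_V^2.$$

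(b) *There are $\lambda_0,c,C>0$ and a neighborhood $\mathcal O\subset\mathcal M$ of $q_0$ on which*
$$\mathcal Q(z,z)+\lambda_0\|Iz\|_2^2\ge c\|z\|_V^2,\qquad\|w\|_X\le C(\|\mathcal Lw\|_Y+\|w\|_V).\tag{2.5}$$
*For $q\in\mathcal O$, $\lambda\ge\lambda_0$ and $\mu\in\mathbb R$, the operator $\mathcal L+\lambda I+\mu\,v\times I$ is an isomorphism from $T_q\mathcal M$ onto the tangent fields in $Y$.*

*Proof.* In the variable $s=\log r$, the Jacobi operator of $R\omega$ is
$$\mathcal J=r^{-2}(-\partial_s^2-\partial_s+\mathcal A),$$
where $\mathcal A+2$ is the Hodge Laplacian on vector fields on $S^2$. The eigenvalues of $\mathcal A$ are $l(l+1)-2$ for $l\ge1$. Its kernel is six-dimensional and contains the three rotation fields.

(a) Since $\mathcal A\ge0$, compactly supported fields $\xi\perp R\omega$ satisfy
$$\int\big(|\nabla\xi|^2-2r^{-2}|\xi|^2\big)\ge\int|\xi_r|^2\ge\frac14\int r^{-2}|\xi|^2.$$
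So the left side controls $\frac19\int|\nabla\xi|^2$. Near $\Sigma$, the coefficients of $E''(q_0)$ differ from those of this form by a relative error $O(r)$. Away from $\Sigma$, its principal part is positive. By a partition of unity, $E''(q_0)+K$ is bounded below by a coercive form plus a compact one.

If (a) failed, we could find unit vectors $z_j\rightharpoonup z$ violating it with $\eta_j\uparrow1$, $\lambda_j\to\infty$ and $c_j\to0$. Then $Iz=0$, so $z=0$. The compact terms would tend to zero, contradicting coercivity.

(b) The first inequality follows from (a) and continuity in $q$.

We next recall the standard theory on a cone [17]. The indicial roots of $\mathcal J$ solve $\gamma(\gamma+1)=l(l+1)-2$, and the only root in $(-1,\frac32]$ is $0$. If $\gamma$ is not a root, then $\mathcal J:\mathcal H^3_\gamma\to\mathcal H^1_{\gamma-2}$ is invertible on $\mathbb R^3\setminus\{0\}$. Solutions for two such weights differ by homogeneous solutions of intermediate degree. For square-summable weighted norms this follows by Fourier transform in $s$. The version with suprema follows by decomposing the source dyadically and using two neighboring weights.

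Work at $q_0$, and first require $w_a=0$. For a tangent $f\in Y$, the Lax–Milgram theorem gives a unique $w_\xi\in H^1$ with $(\mathcal L+\lambda_0I)w=f$. Interior estimates on annuli give $w_\xi\in\mathcal H^3_{-1/2}$. Near $\Sigma$,
$$\pi'^{-1}(\mathcal L+\lambda_0I)-\mathcal J:\mathcal H^3_\gamma\to\mathcal H^1_{\gamma-1}.$$
The cone theory therefore gives $w_\xi\in\ker\mathcal A+\mathcal H^3_{1/2}$, and then $w_\xi\in\ker\mathcal A+\mathcal H^3_1$. Thus $\mathcal L+\lambda_0I$ is an isomorphism on $\mathcal H^3_1$ enlarged by the $6N$ cut-off kernel fields.

The space $T_{q_0}\mathcal M$ is obtained from this one by removing $3N$ kernel directions and adding the $3N$ components of $w_a$. On it the operator therefore has index zero. It is injective by (2.4) and the first inequality in (2.5). Hence it is invertible, uniformly for $q$ near $q_0$, which gives the second inequality. Adding $(\lambda-\lambda_0)I+\mu\,v\times I$ is a compact perturbation that preserves coercivity. ∎

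For a path $q(t)$, write $w=\dot q$ and $p=Iw=(\partial_tn)\circ\Phi_a$. Equation (1.3) becomes $\mathcal F(q,w):=\tau(q)+v\times I(q)w=0$. By (2.3), this is equivalent to
$$\Omega(w,\phi)+E'\phi=0\qquad\text{for all }\phi\in V.\tag{2.6}$$
We call $n_0$ **admissible** if there are $w_0\in T_{q_0}\mathcal M$ and $z_0\in V$ such that
$$\mathcal F(q_0,w_0)=0,\qquad\partial_q\mathcal F(q_0,w_0)[w_0]+n_0\times I(q_0)z_0=0.\tag{2.7}$$
These are the equation and its first time derivative at $t=0$.

**Lemma 2.3 (The exterior derivative of $\Omega$).** *For $q\in\mathcal M$ and $z,w,\phi\in V$,*
$$\Omega'[z](w,\phi)+\Omega'[w](\phi,z)+\Omega'[\phi](z,w)=4\pi\sum_i\sigma_i\det(z_i,w_i,\phi_i).\tag{2.8}$$

*Proof.* By (2.2) and density, we may assume that the $\xi$-components are smooth and vanish near $\Sigma$. Let $n$ be the family of maps with coordinates $q+s_1z+s_2w+s_3\phi$, and put $J_{jk}=n\cdot(\partial_{s_j}n\times\partial_{s_k}n)$. Off the singular points, the cyclic sum of $\partial_{s_1}J_{23}$ is zero, because three tangent vectors are linearly dependent.

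Integrate over the complement of moving balls of radius $\rho$ around these points. On the $i$-th sphere,
$$J_{23}=\sigma_i\rho^{-2}\,\omega\cdot(w_i\times\phi_i)+O(\rho^{-1}).$$
As $\rho\to0$, the contribution of this sphere to $-\partial_{s_1}\int J_{23}$ tends to
$$\sigma_i\int_{S^2}(z_i\cdot\omega)\,\omega\cdot(w_i\times\phi_i)=\tfrac{4\pi}3\sigma_i\det(z_i,w_i,\phi_i).$$
Summing cyclically proves (2.8). ∎

### 2.2. A priori estimates

Consider a path $q(t)\in\mathcal O$, on an interval starting at $0$ of length at most $T\le1$, with $q(0)=q_0$ and $\dot q(0)=w_0$. Define angular velocities $\theta_i$ by $\dot R_i\omega=\theta_i\times R_i\omega$, and assume
$$\|\dot q\|_X+\|\ddot q\|_V\le M,\qquad\int|\dot\theta|^2dt\le M^2.\tag{2.9}$$
The path need only be Lipschitz in $\mathcal M$. Time derivatives are then taken under the integral sign, for almost every $t$.

Locally in time, regular solutions are exactly the paths that satisfy (2.6) and (2.9) for some $M$. This follows from the chain rule, once we note that $\tau=-v\times p\in H^2_{\rm loc}$ gives $v\in H^4_{\rm loc}$ off $\Sigma$.

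Constants $c_0,C_0$ depend only on the initial data. Constants $C_M$ may also depend on $M$.

**Lemma 2.4 (The symmetrization).** *Let $k\in\{0,2\}$, and let $\Gamma_i(t)$ be the antisymmetric matrix given by $\Gamma_ib=2\pi\sigma_i\,b\times\dot a_i$. There are symmetric forms $S(t)$ and operators $B(t)$ on $V$ such that*
$$E''(z,\phi)+\Omega'[z](w,\phi)+k\,\Omega'[w](z,\phi)=S(z,\phi)+\Omega(Bz,\phi)+\sum_i\phi_i\cdot\Gamma_iz_i,\tag{2.10}$$
$$(Bz)_a=0,\qquad\|B\|\le C_M,\qquad\int\|\dot S\|\,dt\le C_MT^{1/2}.$$
*If $T$ is small depending on $M$, then $c_0\|z\|_V^2\le S(z,z)\le C_0\|z\|_V^2$.*

*Proof.* By (2.8),
$$\Omega'[z](w,\phi)=S_1(z,\phi)+\tfrac12\Omega'[w](z,\phi)+\sum_i\phi_i\cdot\Gamma_iz_i,$$
where $S_1$ is the symmetric part of the left side.

Put $\Theta=\sum\chi_i\theta_i$. For fixed $z\in V$, consider the tangent field
$$P\big(\partial_t(Iz)-\Theta\times Iz\big).$$
We claim that its $H^1$ norm is at most $C_M\|z\|_V$. For the part containing $z_\xi$ this follows from Hardy's inequality. Near $a_i^0$, the part containing $z_a$ is $-P\,z_i\cdot\nabla(v_t-\theta_i\times v)$. It lies in $\mathcal H^2_0\subset H^1$, because $v_t-\theta_i\times v\in\mathcal H^3_1$. Away from $\Sigma$ the bound is immediate.

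The field therefore equals $IB_1z$, with $(B_1z)_a=0$ and $\|B_1\|\le C_M$. The determinant is invariant under rotations and vanishes on three tangent vectors. Hence
$$\Omega'[w](z,\phi)=\Omega(B_1z,\phi)+\Omega(z,B_1\phi)=2\Omega(B_1z,\phi)-S_2(z,\phi),$$
where $S_2(z,\phi)=\Omega(B_1z,\phi)+\Omega(B_1\phi,z)$ is symmetric.

By (2.2), $\|\dot S_1\|+\|\dot S_2\|\le C_M(1+|\dot\theta|)$. The forms $S_1(0)$ and $S_2(0)$ depend only on $(q_0,w_0)$. They are compact, by the compactness of $I:V\to L^2$ and the last argument of Lemma 2.1.

Choose $\lambda,\eta$ by Lemma 2.2(a) for $K=S_1(0)-(k+\frac12)S_2(0)$. Define $B_2$ by $IB_2z=\lambda\eta^2\,v\times Iz\in H^1$. Then $(B_2z)_a=0$ and $\Omega(B_2z,\phi)=\lambda\int\eta^2Iz\cdot I\phi$. The lemma holds with
$$S=E''+S_1-(k+\tfrac12)S_2+\Omega(B_2\cdot,\cdot),\qquad B=(2k+1)B_1-B_2.\qquad∎$$

It remains to control the last term in (2.10). Fix $i$ and drop that index. We work in a ball $r<\rho_0$ on which $\Phi_a$ is a translation. Let $\langle f\rangle$ be the average of $f$ over the sphere of radius $r$, and put
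$$[f]=\langle f\rangle+\mathrm i\langle v\times f\rangle\in\mathbb C^3,\qquad\|F\|_*^2=\int_0^{\rho_0}|F|^2r^2\,dr.$$
For tangent $f$ we have $[v\times f]=-\mathrm i[f]$. Define a complex matrix $H(r,t)$ by $Hb=r[b\cdot\nabla v]$ for $b\in\mathbb R^3$. Then
$$[p]=[v_t]-r^{-1}H\dot a.\tag{2.11}$$
Since $v-R\omega$ and its time derivative lie in $\mathcal H^3_1$,
$$H=\tfrac23R+O(r),\qquad|H_r|+|H_t|+|H_{rt}|\le C_M,\qquad\int_\rho^{2\rho}|H_{rr}|^2dr\le C_M/\rho.\tag{2.12}$$
We fix $\rho_0$ so small that $H^{-1}$ is bounded for all $q\in\mathcal O$.

For $e$ tangent to $S^2$ at $\omega$, let $\mathcal Dv(e)=\partial_ev+\sigma\,v\times\partial_{\omega\times e}v$, where the derivatives are angular. In an oriented orthonormal frame, the usual splitting of the energy density into a square and a Jacobian reads
$$|\nabla_\omega v|^2v=\tfrac12|\mathcal Dv|^2v+2\sigma\,\partial_1v\times\partial_2v.$$
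The last term has average zero by Stokes' theorem. Therefore
$$[\tau]=\Delta\langle v\rangle+\Big\langle\Big(|v_r|^2+\frac{|\mathcal Dv|^2}{2r^2}\Big)v\Big\rangle+\mathrm i\,r^{-2}\partial_r\big(r^2\langle v\times v_r\rangle\big).\tag{2.13}$$
Both $v_r$ and $\mathcal Dv$ vanish when $v=R\omega$. Consequently, with norms at most $C_M$,
$$v_r,\ \partial_tv_r\in\mathcal H^2_0,\qquad\mathcal Dv,\ \partial_t\mathcal Dv\in\mathcal H^2_1.\tag{2.14}$$

**Lemma 2.5 (The boundary flux estimate).** *Let $b(t)\in\mathbb R^3$ be Lipschitz. Let $Z(r,t)\in\mathbb C^3$ be continuous in $r$ up to $0$, with $rZ\in L^\infty_tH^2(0,\rho_0)\cap W^{1,\infty}_tH^1(0,\rho_0)$. Assume that*
$$Z_t-r^{-1}H\dot b+\mathrm i\Delta Z=F+\partial_tF_1,\qquad\operatorname{Re}Z(0,t)=0,\tag{2.15}$$
$$|b|+\|rZ\|_{H^1}\le\Lambda,\qquad\int\|F\|_*^2\,dt\le T\Lambda^2.$$
*Then, for every $t$ in the interval,*
$$\int_0^t|Z(0,s)|^2ds+\Big|\int_0^t\dot b\cdot\Gamma b\,ds\Big|\le C_MT^{1/5}\Lambda^2+C_{M,T}\,\mathcal R,$$
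*where $\mathcal R=\Lambda\sup\|F_1\|_*+\int\|F_1\|_*\big(|\dot b|+\|rZ_t\|_{H^1}\big)dt$.*

*Proof.* Set $U=H^{-1}rZ$. Then $U(0,t)=0$, $\|U\|_{H^1}\le C_M\Lambda$, and
$$H(U_t-\dot b+\mathrm iU_{rr})=r(F+\partial_tF_1)-H_tU-2\mathrm iH_rU_r-\mathrm iH_{rr}U.$$
The last three terms have $L^2(dr)$ norm at most $C_M\Lambda$. For the final one, (2.12) gives
$$\|H_{rr}U\|_{L^2(J)}\le C_M\big(\|U/r\|_{L^2(J)}+\|U_r\|_{L^2(J)}\big)$$
on each dyadic interval $J$, and we sum the squares using Hardy's inequality.

Let $\rho=\rho_0T^{2/5}$ and $\Psi=\chi(r/\rho)(U-b)$, where $\chi$ is a real cutoff supported in $[0,1)$ and equal to $1$ near $0$. Then
$$\Psi_t+\mathrm i\Psi_{rr}=G+\chi H^{-1}r\,\partial_tF_1,\qquad\int\|G\|_2\,dt\le C_MT\rho^{-3/2}\Lambda,$$
and $\|\Psi_r\|_2\le C_M\rho^{-1/2}\Lambda$. At $r=0$, the value $\Psi=-b$ is real, and $\Psi_r=\frac32R^TZ$ is purely imaginary.

For a Lipschitz Hermitian matrix $A(t)$, integration by parts gives
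$$\begin{aligned}\frac d{dt}\operatorname{Im}\int\Psi^*A\Psi_r\,dr={}&-\big(\Psi_r^*A\Psi_r+\operatorname{Im}\Psi^*A\Psi_t\big)\big|_{r=0}\\&+\operatorname{Im}\int\big(2(\Psi_t+\mathrm i\Psi_{rr})^*A+\Psi^*\dot A\big)\Psi_r\,dr.\end{aligned}$$
For $A=\mathrm{Id}$ the boundary expression in parentheses is $\frac94|Z(0,t)|^2$. For $A=\mathrm i\Gamma$ it is $b\cdot\Gamma\dot b=-\dot b\cdot\Gamma b$.

Now integrate in time. Since $A$ is Hermitian, the endpoint terms satisfy
$$\Big|\operatorname{Im}\int\Psi^*A\Psi_r\Big|=\Big|\operatorname{Im}\int\chi^2(U-b)^*AU_r\Big|\le C_M\rho^{1/2}\Lambda^2.$$
The terms containing $G$ or $\dot A$ contribute at most $C_MT\rho^{-2}\Lambda^2$. Both bounds are $C_MT^{1/5}\Lambda^2$. After an integration by parts in time, the term containing $\partial_tF_1$ is at most $C_{M,T}\mathcal R$. ∎

### 2.3. Construction of the solution

Let $n_0$ be admissible. We prove the existence part of Theorem 1.1 in five steps.

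**Step 1. The approximate equation.** Define the following fields in $Y$, all evaluated at $q_0$:
$$p_0=Iw_0,\qquad p_1=Iz_0+I'[w_0]w_0,\qquad\tau_1=\tau'[w_0].$$
Write $\nabla_t=P\partial_t$. For small $\varepsilon>0$ and $\nu=\sqrt\varepsilon$, consider
$$(1+\varepsilon\nabla_t)\tau+v\times p=\mathcal N,\qquad\mathcal N=P\big(\nu(p-p_0-tp_1)+\varepsilon\tau_1\big),\tag{2.16}$$
with $q(0)=q_0$. Equivalently,
$$(\varepsilon\mathcal L+\nu I-v\times I)\dot q=\tau+P\big(\nu(p_0+tp_1)-\varepsilon\tau_1\big).$$
By Lemma 2.2(b), this is a smooth ordinary differential equation on $\mathcal O$. Its local solution is smooth in time and satisfies $\dot q(0)=w_0$. The weak form is
$$\Omega(w,\phi)+E'\phi+(\varepsilon\mathcal Q+\nu g)(w,\phi)=\int\big(\nu(p_0+tp_1)-\varepsilon\tau_1\big)\cdot I\phi.\tag{2.17}$$
For small $\varepsilon$, (2.5) gives
$$(\varepsilon\mathcal Q+\nu g)(\phi,\phi)\ge c_0\big(\varepsilon\|\phi\|_V^2+\nu\|I\phi\|_2^2\big).\tag{2.18}$$

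Put $z=\ddot q$ and $d=z(0)-z_0$. Differentiating (2.16) at $t=0$ and using (2.7), we get
$$\varepsilon P\tau_{tt}(0)=\nu Id-v\times Id.$$
Differentiating (2.3) twice gives $-\int\tau_{tt}(0)\cdot I\phi=\mathcal Q(z(0),\phi)+O(\|\phi\|_V)$, with a constant independent of $\varepsilon$. Taking $\phi=d$ yields $(\varepsilon\mathcal Q+\nu g)(d,d)\le C_0\varepsilon\|d\|_V$. Hence $\|d\|_V\le C_0$ and $\|Id\|_2\le C_0\varepsilon^{1/4}$, so
$$\|z(0)\|_V\le C_0,\qquad\|P\tau_{tt}(0)\|_2\le C_0\varepsilon^{-3/4}.\tag{2.19}$$

We use a continuity argument. Suppose that on an initial interval of length at most $T$,
$$\mathcal E(t):=\|z(t)\|_V^2+\int_0^t\big(\varepsilon\|\dot z\|_V^2+\nu\|I\dot z\|_2^2\big)\le M_1^2,\qquad\|w\|_X\le M_2,\qquad\int|\dot\theta|^2\le1.\tag{2.20}$$
Then (2.9) holds with $M=M_1+M_2+1$. We will choose $M_1$, $M_2$, $T$ and an upper bound for $\varepsilon$, in that order.

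**Step 2. The estimate at the Bloch points.** By (2.1) and (2.2), $\|v_{tt}\|_{H^1}\le C_M$ and $\|p_{tt}-I\dot z\|_2\le C_M$. Applying $\nabla_t^2$ to (2.16) therefore gives
$$\|(1+\varepsilon\nabla_t)\nabla_t^2\tau\|_2\le2\|I\dot z\|_2+C_M.$$
Differentiating $v\cdot\tau=0$ shows that $\|\tau_{tt}-\nabla_t^2\tau\|_2\le C_M$. Pairing with $\nabla_t^2\tau$ and using (2.19) and (2.20), we obtain
$$\varepsilon\sup\|\tau_{tt}\|_2^2+\int\|\tau_{tt}\|_2^2\,dt\le C_M\varepsilon^{-1/2}.\tag{2.21}$$

Near a Bloch point, (2.16) and (2.11) give
$$[v_t]-r^{-1}H\dot a+\mathrm i[\tau]=\mathrm i[\mathcal N]-\mathrm i\varepsilon[\nabla_t\tau].\tag{2.22}$$
Differentiate this twice, and put $Z=[v_{tt}]=\partial_t[v_t]$ and $b=\ddot a$. Since $\|H_t/r\|_*+\|H_{tt}/r\|_*\le C_M$, the first two terms give $Z_t-r^{-1}H\dot b$, up to an error of norm at most $C_M$.

For the third term we use (2.13). By (2.14),
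$$\Big|\partial_t^2\Big(\Big(|v_r|^2+\frac{|\mathcal Dv|^2}{2r^2}\Big)v\Big)\Big|\le C_M\Big(|\nabla v_{tt}|+\frac{1+|v_{tt}|}r\Big).$$
Also,
$$\partial_t^2(v\times v_r)=\partial_r(v\times v_{tt})+2v_{tt}\times v_r+2v_t\times v_{tr}.$$
By (2.1) and (2.14), applying $r^{-2}\partial_r(r^2\,\cdot)$ to the last two terms gives functions bounded in $L^2$. Thus $\|\partial_t^2[\tau]-\Delta Z\|_*\le C_M$.

It follows that the equation in (2.15) holds with $F_1=-\mathrm i\varepsilon\,\partial_t[\nabla_t\tau]$ and
$$\|F\|_*\le C_M(1+\nu\|I\dot z\|_2),\qquad\|F_1\|_*\le C_M\varepsilon(1+\|\tau_{tt}\|_2).$$
At $r=0$ we have $Z=\frac{2\mathrm i}3\dot\theta$, which gives the boundary condition. The required regularity holds because $q$ is smooth in time with values in $\mathcal M$. Moreover,
$$|b|+\|rZ\|_{H^1}\le C_M,\qquad|\dot b|+\|rZ_t\|_{H^1}\le C_M(1+\|\dot z\|_V).$$

For $\nu\le T$, Lemma 2.5 applies with $\Lambda=C_M$. By (2.20) and (2.21), $\mathcal R\le C_M\varepsilon^{1/4}$. Therefore
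$$\int_0^t|\dot\theta|^2+\sum_i\Big|\int_0^t\dot z_i\cdot\Gamma_iz_i\Big|\le C_MT^{1/5}+C_{M,T}\,\varepsilon^{1/4}.\tag{2.23}$$

**Step 3. The energy estimate.** Differentiate (2.17) twice with $\phi$ fixed, and apply Lemma 2.4 with $k=2$. This gives
$$\Omega(\dot z+Bz,\phi)+S(z,\phi)+\sum_i\phi_i\cdot\Gamma_iz_i+(\varepsilon\mathcal Q+\nu g)(\dot z,\phi)=f(\phi)+e(\phi).\tag{2.24}$$
Here $f=-E'''(w,w,\cdot)-\Omega''[w,w](w,\cdot)$. By (2.2), $\|f(0)\|_{V^*}\le C_0$ and $\|\dot f\|_{V^*}\le C_M$.

The functional $e$ collects the remaining terms, each of which has a factor $\varepsilon$ or $\nu$. The only one not controlled by (2.2) and (2.9) is $\varepsilon\int\tau_{tt}\cdot I'[w]\phi$, which comes from (2.4). Thus
$$\|e\|_{V^*}\le C_M(\nu+\varepsilon\|\tau_{tt}\|_2),\qquad\varepsilon^{-1}\int\|e\|_{V^*}^2\,dt\le C_M(T+\varepsilon^{1/2}).$$

Take $\phi=\dot z+Bz$ in (2.24). The first term vanishes, and $\phi_i=\dot z_i$. By Young's inequality and $\nu^2=\varepsilon$, the terms $e(\dot z)$ and $(\varepsilon\mathcal Q+\nu g)(\dot z,Bz)$ are absorbed by (2.18), at an integrated cost of $C_M(T+\varepsilon^{1/2})$. We integrate $f(\dot z)$ by parts in time. With (2.19) and (2.23), this yields
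$$\mathcal E(t)\le C_0+C_MT^{1/5}+C_{M,T}\,\varepsilon^{1/4}.\tag{2.25}$$

**Step 4. The elliptic estimate.** Let $u=\nabla_t\tau=-\mathcal Lw$. Differentiating (2.16) once gives
$$\varepsilon u_t+u=-v\times p_t+\nabla_t\mathcal N-\varepsilon(v_t\cdot u)v.\tag{2.26}$$
The last two terms have $Y$ norm at most $C_M\nu$. Since $p_t=Iz+I'[w]w$,
$$\|p_t\|_Y\le C_0\|z\|_V+C_0\big(|w_a|+\|w_\xi\|_{2,0}\big)^2.$$

We have $\|w-w_0\|_V\le MT$ and $\|w\|_X\le M$. The rotation parameters are finite-dimensional, and $\mathcal H^3_1\subset\mathcal H^2_0$ is compact. So $w$ is within distance $1$ of $w_0$ in $\mathbb R^{3N}\times\mathcal H^2_0$, once $T$ is small depending on $M$. Solving (2.26) by the integrating factor and using (2.5), we obtain
$$\|w\|_X\le C_0(1+M_1)+C_M\nu.\tag{2.27}$$

**Step 5. Passage to the limit.** Choose $M_1$ large compared with $C_0$, and then $M_2$ large compared with $C_0(1+M_1)$. For small $T$, and then small $\varepsilon$, the estimates (2.23), (2.25) and (2.27) strictly improve (2.20). The path stays in a smaller neighborhood of $q_0$ and has bounded speed in $\mathcal M$. It therefore extends to all of $[0,T]$ with these bounds.

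As $\varepsilon\to0$, a subsequence converges in $C^1([0,T];V)$, and off $\Sigma$ in $C([0,T];H^2_{\rm loc})$. The limit lies in $\mathcal O$ and satisfies (2.9), by weak lower semicontinuity on each annulus. Both $\mathcal N$ and $\varepsilon\nabla_t\tau$ tend to zero in $L^\infty_tL^2$. Hence the limit is a regular solution.

Taking $\phi=w$ in (2.6) gives conservation of energy. Since $|\partial_tn|+|\nabla n|\le C/|x-a_i(t)|$ near each curve, a cutoff argument extends $\partial_tn=\operatorname{div}(n\times\nabla n)$ across the curves. Finally, averaging $p=v\times\tau$ over spheres and using (2.11) and (2.12) gives
$$r^{-2}\partial_r\big(r^2\langle v\times v_r\rangle\big)=-\frac2{3r}R\dot a+O(1).$$
Thus $\langle v\times v_r\rangle=-\frac13R\dot a+O(r)$, which is (1.4). ∎

### 2.4. Proof of Proposition 1.2

Suppose that $n_0$ is smooth off its Bloch points, and that near $a_i^0$ it solves the travelling wave equation
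$$\tau=v\times(c_i\cdot\nabla v).\tag{2.28}$$
Then the first condition in (2.7) is solved by $w_0=(c,\xi_1)$, with $\xi_1$ smooth and zero near $\Sigma$. The field $\partial_q\mathcal F(q_0,w_0)[w_0]$ is also smooth and zero near $\Sigma$. It is tangent, because $\mathcal F\cdot v\equiv0$ and $\mathcal F(q_0,w_0)=0$. So the second condition can be solved as well. Thus $n_0$ is admissible, with $\dot a_i(0)=c_i$.

The map $R_i\omega$ solves (2.28) with $c_i=0$, which proves the first assertion. On the unit ball, $\mathcal J:\mathcal H^3_1\to\mathcal H^1_{-1}$ has a bounded right inverse. The implicit function theorem then solves (2.28) for small $c_i$, with $v-R_i\omega\in\mathcal H^3_1$. Rescaling gives a solution on a smaller ball for every $c_i$, and it is smooth off the origin. Since $|v-R_i\omega|\le Cr$, we can join it to $R_i\omega$ on any small annulus by a cutoff and normalization. This proves the last assertion.

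For density, recall that maps smooth off a finite set are dense in $H^1(\mathbb T^3;S^2)$ [4, 12]. At each singular point, choose a small $\rho$ for which $\rho\int_{\partial B_\rho}|\nabla n|^2$ is small, and replace $n$ in $B_\rho$ by the homogeneous extension of its boundary values. Maps of $S^2$ are classified by degree, so these boundary values have an extension whose only singularities are finitely many exact maps $R\omega$. Insert a rescaled copy of that extension in a much smaller ball, and smooth near the two spheres. The total change in $H^1$ is arbitrarily small. ∎

## 3. Uniqueness

We now complete the proof of Theorem 1.1. The set of times at which two regular solutions agree is closed. So it suffices to show that agreement at one time, which we call $0$, persists for a short time. Build the chart of Section 2.1 at their common value.

For small $T$, the corresponding paths $q$ and $\tilde q$ satisfy (2.6) and (2.9). Since $I$ is injective, they have the same initial velocity. Put
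$$z=\tilde q-q,\qquad\Lambda=\sup_{[0,T]}\|z\|_V.$$
Extend $z$ by zero to negative times. Taylor's formula gives $\|\dot z\|_V\le2\Lambda/s+Ms$ for all $s>0$. Hence
$$\|\dot z\|_V^2\le C_M\Lambda.\tag{3.1}$$

**Step 1. The equation for the difference.** Expand (2.6) along $q_s=q+sz$, and apply Lemma 2.4 to $q$ with $k=0$. This gives
$$\Omega(\dot z+Bz,\phi)+S(z,\phi)+\sum_i\phi_i\cdot\Gamma_iz_i=f(\phi),\tag{3.2}$$
where, with the forms evaluated at $q_s$,
$$f=-\int_0^1(1-s)\Big(E'''(z,z,\cdot)+\Omega''[z,z](\dot q_s,\cdot)+2\Omega'[z](\dot z,\cdot)\Big)ds.$$
The path $q_s$ need not lie in $\mathcal M$, but (2.2) applies to it.

The vectors $z,\dot z,\dot q_s$ are bounded in $\mathcal B$, and $\ddot z,\ddot q_s$ are bounded in $V$. Thus every term of $\dot f$ is bounded in $V^*$ by $C_M\|z\|_V$, except $\Omega'[\dot z](\dot z,\cdot)$. That term is controlled by (3.1). Therefore
$$f(0)=0,\qquad\|\dot f\|_{V^*}\le C_M\Lambda.\tag{3.3}$$

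**Step 2. The boundary flux.** Near a Bloch point, put $\delta=\tilde v-v$ and $b=z_i$, and define
$$Z=\langle\delta\rangle+\mathrm i\langle v\times\delta\rangle.$$
Then $\|\delta\|_{H^1}+|b|+\|rZ\|_{H^1}\le C_M\Lambda$. Also $\operatorname{Re}Z(0,t)=\langle(\tilde R-R)\omega\rangle=0$, and (2.9) gives the regularity required in Lemma 2.5.

Both solutions satisfy (2.22) with right side zero, each with its own bracket and matrix $H$. To subtract these equations, we use
$$\tilde v\times\tilde v_t-v\times v_t=\partial_t(v\times\delta)+\delta\times(v_t+\tilde v_t),$$
together with the same identity for $\partial_r$. By (2.14), the difference of the middle terms in (2.13) is at most
$$C_M\big\langle|\nabla\delta|+|\delta|/r\big\rangle.$$
The same bound holds for $(\tilde H-H)/r$. Finally, (2.1) and (2.14) give
$$\big\|r^{-2}\partial_r\big(r^2\,\delta\times(v_r+\tilde v_r)\big)\big\|_2\le C_M\|\delta\|_{H^1}.$$

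Thus (2.15) holds with $F_1=0$ and $\|F\|_*\le C_M\Lambda$. Lemma 2.5 yields
$$\Big|\int_0^t\dot z_i\cdot\Gamma_iz_i\Big|\le C_MT^{1/5}\Lambda^2.\tag{3.4}$$

**Step 3. Conclusion.** Take $\phi=\dot z+Bz$ in (3.2), integrate in time, and integrate $f(\dot z)$ by parts. By Lemma 2.4, (3.3) and (3.4),
$$\Lambda^2\le C_MT^{1/5}\Lambda^2.$$
For small $T$ this forces $\Lambda=0$. ∎

## Appendix. The Oseen–Frank equation without damping

We prove Theorem 1.3. All constants below are independent of $(\alpha,\beta)$.

As in [13], adding a null Lagrangian makes $W$ a uniformly positive quadratic form in $\nabla n$. Use the chart $n=\pi(\xi)$ with $m$ smooth, and let $E$ now be the Oseen–Frank energy. We identify derivatives of $E$ with $L^2$ gradients. Equation (1.1) becomes
$$A(\xi)\dot\xi+E'(\xi)=0,\qquad A=\pi'^{\,T}(\alpha-\beta\,n\times)\pi'.$$
The matrix $A$ is uniformly invertible, and its symmetric part is nonnegative. The equation determines initial derivatives $w_0\in H^3$ and $z_0\in H^1$.

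For large $\lambda$ and $\xi$ near $\xi_0$ in $H^3$, the operator $S=E''(\xi)+\lambda$ is coercive on $H^1$. By elliptic regularity it is an isomorphism from $H^3$ to $H^1$. The bounds on $E$ in (2.2) hold with $V=H^1$ and $\mathcal B=W^{1,\infty}$.

**Step 1. The approximate equation.** We solve the ordinary differential equation
$$(A+\varepsilon S)\dot\xi+E'(\xi)=\varepsilon S(\xi_0)w_0,\qquad\xi(0)=\xi_0,$$
in $H^3$. Put $w=\dot\xi$ and $z=\ddot\xi$. Then $w(0)=w_0$, and at $t=0$
$$(A+\varepsilon S)(z-z_0)=-\varepsilon\big(Sz_0+E'''(w_0,w_0)\big).$$
Testing with $z(0)-z_0$ gives $\|z(0)\|_{H^1}\le C_0$.

**Step 2. Uniform estimates.** Assume $\|z\|_{H^1}\le M_1$ and $\|w\|_{H^3}\le M_2$. Differentiating twice gives
$$A(\dot z+Bz)+Sz+\varepsilon S\dot z=f+e,$$
where
$$ABz=2A'[w]z+A'[z]w-\lambda z,\qquad f=-E'''(w,w)-A''[w,w]w.$$
The operator $B$ is bounded on $H^1$ by $C_M$. Moreover, $\|f(0)\|_{H^{-1}}\le C_0$, $\|\dot f\|_{H^{-1}}\le C_M$ and $\|e\|_{H^{-1}}\le C_M\varepsilon$. Test with $\dot z+Bz$, discard the nonnegative term containing $A$, and integrate $f(\dot z)$ by parts. We obtain
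$$\|z\|_{H^1}^2\le C_0+C_MT.$$

Differentiating once gives
$$(1+\varepsilon\partial_t)(Sw)=\lambda w-Az-A'[w]w.$$
By interpolation, $\|w-w_0\|_{H^2}\le C_MT^{1/2}$. Since $\|A'[w]w\|_{H^1}\le C_0\|w\|_{H^2}^2$, it follows that $\|w\|_{H^3}\le C_0(1+M_1)$ for small $T$.

The continuity and compactness arguments of Section 2.3 now give a solution on a uniform interval. It satisfies $E'(\xi)=-Aw\in L^\infty_tH^3$, so elliptic regularity gives $\xi\in L^\infty_tH^5$.

**Step 3. Uniqueness and dependence on the damping.** Let $\xi$ and $\tilde\xi$ be solutions with the same data and with parameters $(\alpha,\beta)$ and $(\tilde\alpha,\tilde\beta)$. Their difference $d=\tilde\xi-\xi$ satisfies
$$A(\xi)(\dot d+\bar Bd-\psi)+\bar Sd=0,\qquad\bar S=\int_0^1S(\xi+sd)\,ds.$$
Here $\bar B$ is bounded on $H^1$, and $\|\psi\|_{H^1}\le C(|\alpha-\tilde\alpha|+|\beta-\tilde\beta|)$. The form $\bar S$ is symmetric, coercive and Lipschitz in time. Testing with $\dot d+\bar Bd-\psi$ and applying Gronwall's inequality gives
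$$\sup_t\|d\|_{H^1}\le C\big(|\alpha-\tilde\alpha|+|\beta-\tilde\beta|\big).$$
This is the Lipschitz dependence. For equal parameters it gives uniqueness locally in time, and hence on the whole interval. ∎
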